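\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=.7cm,label=\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\THR}{THR}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\reg}{reg}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}^1}
\newcommand{\ii}{\mathbf{i}}

\begin{document}
\begin{center}\LARGE{The Novikov conjecture in real algebraic $K$-theory}
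\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the algebraic $K$-theory Novikov conjecture, over all rings of integers, for every group that coarsely embeds in Hilbert space. This includes all amenable groups, and no finiteness of the homology is assumed. We deduce that for these groups the assembly map in Hermitian $K$-theory is rationally injective. The main step is a localization estimate on the cyclic Bar construction of an arbitrary finitely generated group. It shows that the pairing of a group cocycle with algebraic $K$-theory, however fast the cocycle grows, depends only on classes in the $K$-theory of a weighted $\ell^1$-algebra.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The cyclotomic trace was invented to study the assembly map
\[
BG_+\wedge K(\Z)\longrightarrow K(\Z[G])
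\]
of a discrete group $G$. The $K$-theoretic Novikov conjecture states that this map is injective on rational homotopy groups. B\"okstedt, Hsiang and Madsen \cite{BHM} proved it when every $H_n(G;\Z)$ is finitely generated. This hypothesis comes from the method: the trace lands in a $p$-complete spectrum, where divisible homology classes are lost. Similar hypotheses appear in the refinement \cite{LRRV}. Controlled topology gives further cases, such as groups of finite decomposition complexity with suitably finite classifying spaces \cite{RTY,Kas}. For arbitrary groups, Yu \cite{Yu17} proved injectivity with coefficients in the Schatten class operators. Corti\~nas and Tartaglia \cite{CTb} showed that the conjecture over $\Z$ would follow from the rational surjectivity of an assembly map with trace class coefficients.

Real topological Hochschild homology carries trace methods over to Hermitian $K$-theory. Dotto, Moi, Patchkoria and Reeh \cite{DMPR} describe $\THR$ of a group ring by the dihedral Bar construction. They also observe that the trace to $\THR$ of a discrete ring is zero on rational $L$-theory (see also \cite{DO}). Rationally, the real $K$-theory of $\Z[G]$ consists of $L$-theory and of $K$-theory with its involution. For $L$-theory, operator algebras settle the Novikov conjecture for all groups that coarsely embed in Hilbert space \cite{Yu00,STY}. For $K$-theory the corresponding statement was, as far as we know, open even for amenable groups. The purpose of this paper is to prove it.

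We call a group \emph{coarsely embeddable} if each of its finitely generated subgroups admits a coarse embedding into Hilbert space. Amenable groups, groups with the Haagerup property and exact groups are examples. The following is proved in \S\ref{secassembly}.

\begin{theorem*}
Let $G$ be a coarsely embeddable group and $\cO$ the ring of integers of a number field. Then the assembly map
\[
\bigoplus_{p+q=n}H_p(G;\Q)\otimes K_q(\cO)\longrightarrow K_n(\cO[G])\otimes\Q
\]
is injective for every $n$.
\end{theorem*}

\begin{cor*}
Let $G$ be a coarsely embeddable group, and give $\Z[G]$ the anti-involution $g\mapsto g^{-1}$. Then the assembly map $BG_+\wedge\GW(\Z)\to\GW(\Z[G])$ is injective on rational homotopy groups.
\end{cor*}

We detect $K_*(\cO)$ by the Borel regulator, following the plan of \cite{CTb}. In place of surjectivity of an assembly map, we use that the Chern character is \emph{real}: an idempotent $e$ and its adjoint $e^*$ pair equally with every group cocycle. In a $C^*$-algebra $e$ and $e^*$ are equivalent. The difficulty is that a cocycle may grow arbitrarily fast, so that it need not extend to any Banach completion of the group ring.

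Our second result overcomes this for all finitely generated groups. Let $\cL\subset\cK$ be the trace class and the compact operators. For a $G$-$C^*$-algebra $A$, let $\ell^1_\kappa(G;A)$ be the crossed product with norm $\sum_g e^{\kappa|g|}\|a_g\|$. We prove the following in \S\ref{secpairing}.

\begin{theorem*}
For every finitely generated group $G$ there is a constant $\kappa$ with the following property. Let $c$ be a group cocycle of even degree and $X$ a compact convex $G$-space, for instance a point. Then the pairing of $c$ with $K_0(\cL[G])$ vanishes on the kernel of
\[
K_0(\cL[G])\longrightarrow K_0\big(\ell^1_\kappa(G;C(X)\otimes\cK)\big).
\]
\end{theorem*}

The proof takes place on the cyclic Bar construction, regarded as a space of loops in $G$ with a circle action. By periodicity, the pairing with $c$ can be computed in any large even degree $m$, on loops of length $O(m)$. In \S\ref{secloc} we construct a random connection for the circle action. Its curvature has small rank on every loop which does not spend most of its time in one ball of a fixed radius. High powers of the curvature therefore vanish exactly on such loops, and only finitely many values of $c$ enter the pairing. An estimate for the curvature then shows that the resulting cocycles grow at most exponentially in $m$.

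Several ideas are borrowed. The restriction to chains whose length is linear in their degree, together with an invariant random structure that exploits their small number, is an idea that we remember from a recent preprint on the Bass trace conjecture \cite{OAI}. We quote that work from memory and use none of its results. The pairing with group cocycles is that of \cite{CM}, and our reference connection is Kontsevich's \cite{Kon}. The forms in \S\ref{secpairing} are modelled on \cite{GJP}, and the use of convex $G$-spaces is due to Higson \cite{Hig}. The random weights of the appendix are a variant of the exponential shifts of \cite{MPX}, and the rounding step there is Maurey's empirical method.

\begin{remark*}
We do not prove the $K$-theoretic Novikov conjecture for all groups. Coarse embeddability is used exactly once, through Theorem \ref{banach}, to pass from a $C^*$-crossed product to a weighted $\ell^1$-algebra. The $L$-theory summand in the corollary is not new; it is the theorem of \cite{Yu00,STY}.
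\end{remark*}

\subsection*{Notation and conventions}
We write $\ii=\sqrt{-1}$ and $\R(k)=(2\pi\ii)^k\R$. A finitely generated group carries a left invariant word metric $d$, and $\rho\geq1$ is a constant such that balls of radius $R$ have at most $e^{\rho R}$ elements. The symbols $\lesssim$ and $O(\cdot)$ involve absolute constants only. We write $P(m)$ for a polynomial, which may change from line to line. It may depend on all the fixed data, but not on the loop or on the random weights. A \emph{compact convex $G$-space} is a non-empty compact convex subset of a locally convex space on which $G$ acts by affine homeomorphisms.

\section{Background}

\subsection{Cyclic cochains on loops}

An \emph{$m$-loop} in $G$ is a tuple $x=(x_0,\dots,x_m)$, with indices taken modulo $m+1$. Up to left translation, these are the $m$-simplices of the component of the trivial conjugacy class in the cyclic Bar construction. If $G$ is finitely generated, we put
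\[
d_k=d(x_{k-1},x_k),\qquad |x|=d_0+\dots+d_m.
\]
Deleting an entry does not increase the length $|x|$.

A \emph{cyclic $m$-cochain of range $L$} is a $G$-invariant function $\varphi$ on the $m$-loops of length at most $L$ such that $\varphi(x_m,x_0,\dots,x_{m-1})=(-1)^m\varphi(x)$. The coboundary is the alternating sum over the deletions of one entry. We represent group cohomology classes by real, alternating, homogeneous cocycles $c$. These are cyclic cocycles of infinite range.

We regard $a\in B(H)[G]$ as the invariant kernel $a(x,y)=a_{x^{-1}y}$, and we absorb matrices into the Hilbert space $H$. Every element of $K_0(\cL[G])$ has the form $[e]-[\bar e]$, where $\bar e$ is a self-adjoint scalar projection and $e\in\bar e+\cL[G]$ is an idempotent. Suppose that $m$ is even and that $e$ is supported on elements of length at most $L/(m+1)$. We set
\[
\langle\varphi,e\rangle=\sum_{x:\,x_m=1}\varphi(x)\Tr\Big(\prod_{k=0}^m e(x_{k-1},x_k)-\prod_{k=0}^m\bar e(x_{k-1},x_k)\Big).
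\]
This vanishes if $\varphi$ is the coboundary of a cyclic cochain of range $L$. For a cocycle $c$ it is the usual pairing with $K_0$ \cite{CM}.

Taking adjoints reverses loops, and the reversal of $2l+1$ entries has sign $(-1)^l$. So for $c$ of degree $2l$ we have
\begin{equation}\label{adjoint}
\langle c,e^*\rangle=(-1)^l\,\overline{\langle c,e\rangle}.
\end{equation}

\subsection{Banach crossed products}

The next statement combines three known theorems.

\begin{theorem}\label{banach}
Let $G$ be finitely generated and coarsely embeddable, and let $\kappa\geq0$. There is a compact convex $G$-space $X$ such that the map
\[
K_0\big(\ell^1_\kappa(G;C(X)\otimes\cK)\big)\longrightarrow K_0\big((C(X)\otimes\cK)\rtimes_rG\big)
\]
is injective.
\end{theorem}

\begin{proof}
By \cite[Theorem 5.4 and the proof of Theorem 6.1]{STY}, there is a metrizable compact convex $G$-space $X$ such that the groupoid $X\rtimes G$ acts properly on a continuous field of affine Hilbert spaces. By Tu's theorem \cite{Tu}, the identity of $C(X)$ in $KK^{X\rtimes G}$ then factors through a proper $X\rtimes G$-algebra. Since $X$ is compact, $C(X)$ is a retract in $KK^G$ of a proper $G$-$C^*$-algebra.

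The algebra $\ell^1_\kappa(G)$ is an unconditional completion in Lafforgue's sense. By \cite[\S\S1.5--1.7]{Laf}, the map $K_*(\ell^1_\kappa(G;A))\to K_*(A\rtimes_rG)$ is natural for morphisms in $KK^G$, and it is an isomorphism for proper $A$. Hence it is an isomorphism for $A=C(X)\otimes\cK$.
\end{proof}

\subsection{Regulators}\label{secreg}

For a spectrum-valued functor $F$ of unital rings, let $F(\cL[G])$ be the fibre of $F((\C\oplus\cL)[G])\to F(\C[G])$. A rank one projection gives a natural map $F(\C[G])\to F(\cL[G])$.

Let $K^{nil}$ be the fibre of the map from $K$-theory to homotopy $K$-theory $KH$. The Chern characters $K\to HC^-$ and $KH\to HP$ induce a map $K^{nil}_n\to HC_{n-1}$. We pass to cyclic homology over $\C$, apply the operator trace, and project onto the trivial conjugacy class. By Burghelea's calculation \cite{Bur} this gives homomorphisms
\begin{align*}
\ch_G&\colon KH_n(\cL[G])\longrightarrow\prod_{k\in\Z}H_{n-2k}(G;\C),\\
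\reg_G&\colon K^{nil}_n(\cL[G])\longrightarrow\bigoplus_{k\geq1}H_{n+1-2k}(G;\C).
\end{align*}
The composite of either map with assembly is induced by the corresponding map for the trivial group. If $\partial\colon KH_{n+1}\to K^{nil}_n$ is the boundary map, then $\reg_G\circ\partial$ is, up to sign, $\ch_G$ followed by the projection onto the factors with $k\geq1$. We need the following known facts.

\begin{enumerate}
\item The map $K_0(\cL[G])\to KH_0(\cL[G])$ is an isomorphism, and $KH_n(\cL)=0$ for odd $n$. Multiplication by the Bott element is an isomorphism $KH_n(\cL[G])\to KH_{n+2}(\cL[G])$, and it multiplies $\ch_G$ by $\pm2\pi\ii$. See \cite[\S6]{CT} and \cite{CTa}.
\item The value of a cocycle $c$ of degree $2l$ on the component of $\ch_G([e]-[\bar e])$ in $H_{2l}(G;\C)$ is a rational multiple of $\langle c,e\rangle$. See \cite{CM,Kar}.
\item By i), the map $\reg_1$ induces a homomorphism $r_k\colon K_{2k-1}(\C)\to\C/\R(k)$. It is the reduction of Karoubi's regulator \cite{CT,CTb}. Hence it is a non-zero multiple of the Borel regulator \cite{Kar,Ham,Tam}, and of $\log|\cdot|$ for $k=1$.
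\item The maps $r_k$, taken over all embeddings $\cO\to\C$, are jointly injective on $K_{2k-1}(\cO)\otimes\Q$. Moreover $K_{2k}(\cO)\otimes\Q=0$ for $k>0$. These are the theorems of Dirichlet and Borel \cite{Bor}.
\end{enumerate}

\section{Localization on the cyclic Bar construction}\label{secloc}

In this section $G$ is any finitely generated group. We fix $C\geq1$, and we put $L=Cm$ for a large even integer $m$.

\subsection{Loops and connections}

For $n\geq0$, let $E_n$ be the space of tuples $\theta_0\leq\dots\leq\theta_n\leq\theta_{n+1}=\theta_0+L$, modulo translation by $L\Z$. The circle $\R/L\Z$ acts by translation. The quotient is the simplex $\Delta^n$, with barycentric coordinates $t_k=(\theta_{k+1}-\theta_k)/L$.

An $n$-loop $x$ and a point of $E_n$ determine an $L$-periodic step function $\gamma\colon\R\to G$, with value $x_k$ on $[\theta_k,\theta_{k+1})$. Its variation over one period is at most $|x|$. Its \emph{occupation measure} is $\nu=\sum_kt_k\delta_{x_k}$. This is a point of the space $\mathcal P$ of finitely supported probability measures on $G$. Passing to the face $t_k=0$ corresponds to deleting $x_k$, and relabelling cyclically does not change $\gamma$.

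The form
\[
\alpha_0=\frac1{2L}\sum_kt_k\,(d\theta_k+d\theta_{k+1})
\]
is a connection on $E_n$, with integral $1$ over each orbit. It is compatible with faces and with cyclic relabelling, and
\[
-d\alpha_0=L^{-2}\sum_kd\theta_k\wedge d\theta_{k+1}=\sum_{a<b}dt_a\wedge dt_b=:\omega.
\]

A cocycle $c$ of degree $2l$ defines the closed Whitney form
\[
W_c=\sum_{y\in G^{2l+1}}c(y)\,p_{y_0}\,dp_{y_1}\wedge\dots\wedge dp_{y_{2l}}
\]
on the simplices of $\mathcal P$. For $m=2l+2j$, we define a cyclic cocycle by
\[
c_j(x)=\int_{\Delta^m}\omega^j\wedge\nu^*W_c.
\]

\begin{lemma}\label{periodicity}
For every idempotent $e$ as above, $\displaystyle\langle c_j,e\rangle=\frac{(2l)!}{l!}\,\frac{(m/2)!}{m!}\,\langle c,e\rangle$.
\end{lemma}

\begin{proof}
For $a=(a_0<\dots<a_{2l})$, let $w_a$ be $(2l)!$ times the contraction of $dt_{a_0}\wedge\dots\wedge dt_{a_{2l}}$ with the Euler vector field. Then $\nu^*W_c=\sum_ac(x_{a_0},\dots,x_{a_{2l}})w_a$. In the definition of $\langle c_j,e\rangle$, sum over the $x_k$ with $k\notin a$ and use $e^2=e$. This gives
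\[
\langle c_j,e\rangle=\langle c,e\rangle\int_{\Delta^m}\omega^j\wedge\sum_aw_a.
\]
The antisymmetric matrix with all entries above the diagonal equal to $1$ has Pfaffian $1$. Therefore $\sum_adt_{a_0}\wedge\dots\wedge dt_{a_{2l}}=(\sum_k dt_k)\wedge\omega^l/l!$, and so $\sum_aw_a=(2l)!\,\omega^l/l!$ on the simplex. For the same reason $\int_{\Delta^m}\omega^{m/2}=(m/2)!/m!$.
\end{proof}

\subsection{The Fourier map}

Suppose that we are given integers $w,T$, a number $\beta\geq2\rho$, and bounded positive weights $Y_{r,v}$ for $1\leq r\leq T$ and $v\in G$. For a step function $\gamma$ we put
\[
\mu_r(s)=\sum_{v\in G}Y_{r,v}\exp\Big(-\frac\beta w\int_s^{s+w}d(v,\gamma(u))\,du\Big),\qquad\Lambda_r(\gamma)=\int_0^w\mu_r(s)\,ds.
\]
Let $\ell=10^6w$. An \emph{arc} is a right continuous step function $[0,2w]\to G$ of variation at most $\ell$. We prove the next result in Appendix \ref{appweights}.

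\begin{prop}\label{weights}
There are $w$, $T$ and $\beta$ with
\[
2\rho\leq\beta\leq w\leq e^{O(\rho C)},\qquad T\leq\frac{w}{40C},
\]
and with $w/C$ larger than any prescribed absolute constant, for which the following holds. There is a $G$-invariant probability measure on the families of weights $Y_{r,v}\in[e^{-\beta\ell},e^{\beta\ell}]$ such that, almost surely, any two arcs $\gamma,\gamma'$ with $30\ell\leq d(\gamma(0),\gamma'(0))\leq100\ell$ satisfy
\[
\Lambda_r(\gamma)/\Lambda_r(\gamma')\notin[\tfrac13,3]\qquad\text{for some }r.
\]
\end{prop}

We fix these data, which do not depend on $m$, and a family $Y$ with the stated property. We assume $L\geq4w$.

Let $\gamma$ be an $L$-periodic step function with variation at most $L$ per period. Let $\bar\mu_r$ be the probability measure on $\R/L\Z$ with density proportional to $\mu_r$. We call $h=2^iw\leq L/2$, for $i\geq0$, a \emph{scale}. For a scale $h$, let $q_h(s)$ be the proportion of pairs $(u,u')\in[s-h,s+h]^2$ with $d(\gamma(u),\gamma(u'))\leq50\ell$. This function takes values in $[0,1]$ and is $1/h$-Lipschitz. So there is an absolute constant $c_0\geq1$ such that its Fej\'er mean of order $F_h=\lceil c_0L/h\rceil$ differs from it by at most $1/100$ everywhere.

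Put $F=\lceil4L/w\rceil$. We define $z(\gamma)\in\C^N$ to be the vector with coordinates
\begin{align*}
z_{r,n}&=\int e^{2\pi\ii ns/L}\,d\bar\mu_r(s)&&(1\leq r\leq T,\ 1\leq n\leq F),\\
z'_{h,n}&=\frac1L\int_0^Le^{2\pi\ii ns/L}q_h(s)\,ds&&(h\geq2w\text{ a scale},\ 1\leq n\leq F_h).
\end{align*}
We may assume $w\geq16c_0C$, and then
\begin{equation}\label{rank}
N\leq\frac{5TL}{w}+\frac{2c_0L}{w}\leq\frac m4.
\end{equation}

For each loop $x$ of length at most $L$, this defines a Lipschitz map $z\colon E_n\to\C^N$. It is equivariant for the circle, which acts on a coordinate of frequency $n$ with weight $n$. It depends only on $\gamma$, so it is compatible with faces and relabelling. It is unchanged if $x$ and $Y$ are translated by the same element of $G$.

Let $Q(\nu)$ be the $\nu\times\nu$-measure of the pairs at distance at most $50\ell$, and put $\delta=10^{-8}$.

\begin{prop}\label{concentration}
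If $\|z(\gamma)\|^2\leq\delta$, then $Q(\nu)\geq0.95$.
\end{prop}

\begin{proof}
We measure subsets of $\R/L\Z$ with the uniform probability measure, and we put $\lambda=w/L$.

\emph{Good times.} Selberg's polynomials \cite[Chapter 1]{Mon} are a majorant and a minorant of the indicator function of $[0,w]$. They are trigonometric polynomials of degree at most $F$, with means $\lambda\pm1/(F+1)$. These means lie in $[3\lambda/4,5\lambda/4]$, and all their Fourier coefficients have modulus at most $5\lambda/4$. Integrate their translates against $\bar\mu_r$ and apply Chebyshev's inequality. We find that
\begin{equation}\label{flat}
\lambda/2\leq\bar\mu_r([s,s+w])\leq3\lambda/2
\end{equation}
outside a set of $s$ of measure at most $100\sum_n|z_{r,n}|^2$.

Call $s$ \emph{good} if \eqref{flat} holds for all $r$ and the variation of $\gamma$ on $[s-w,s+2w]$ is at most $\ell$. The mean of this variation is at most $3w$. So the set $B$ of times which are not good has measure at most $100\delta+3\cdot10^{-6}=4\cdot10^{-6}$.

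By Proposition \ref{weights}, two good times $s,s'$ never satisfy $30\ell\leq d(\gamma(s),\gamma(s'))\leq100\ell$. Thus $d(\gamma(s),\gamma(s'))<30\ell$ is an equivalence relation on the good times. We call its classes \emph{clusters}. The values of $\gamma$ on different clusters are more than $100\ell$ apart.

\emph{Induction on the scale.} Let $B^*$ be the union of $B$ and the set of $s$ such that, for some scale $h$, the proportion of $B$ in $[s-h,s+h]$ exceeds $1/100$. By the maximal inequality, $B^*$ has measure at most $301\cdot4\cdot10^{-6}<1/200$.

For $s\notin B^*$, let $p_h(s)$ be the proportion of $[s-h,s+h]$ which lies in the cluster of $s$. Define
\[
X_h=B^*\cup\{s\notin B^*: p_{h'}(s)<0.9\text{ for some scale }h'\leq h\},
\]
and let $\xi_h$ be its measure. If $s$ is good, all good times in $[s-w,s+w]$ lie in its cluster. Hence $X_w=B^*$.

Suppose that $s,s'\notin X_h$ and $|s-s'|\leq h$. Their intervals overlap in length at least $h$, and each of the two clusters misses at most $0.2h$ of the overlap. So the two clusters agree. Now let $|\tau|\leq4h$, and apply this to the five points $u+i\tau/4$ for $0\leq i\leq4$. We obtain:
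\begin{equation}\label{lag}
d(\gamma(u),\gamma(u+\tau))\leq50\ell\quad\text{outside a set of $u$ of measure at most }5\xi_h.
\end{equation}

Assume that $\xi_h\leq1/100$ and that $2h$ is a scale. By \eqref{lag}, the mean of $q_{2h}$ is at least $0.95$. If $s\in X_{2h}\setminus X_h$, then $p=p_{2h}(s)$ lies in $[0.45,0.9]$. Other clusters occupy a proportion at least $0.99-p$ of $[s-2h,s+2h]$, so
\[
q_{2h}(s)\leq1-2p(0.99-p)\leq0.84.
\]
At such a point the Fej\'er mean of $q_{2h}$ lies at least $0.1$ below its mean. Chebyshev's inequality gives
\[
\xi_{2h}-\xi_h\leq200\sum_n|z'_{2h,n}|^2.
\]
By induction, $\xi_h\leq1/200+200\delta\leq1/100$ for all scales. The largest scale exceeds $L/4$, so \eqref{lag} covers all $\tau$ modulo $L$. Averaging over $\tau$ gives $Q(\nu)\geq0.95$.
\end{proof}

\subsection{The localizing connection}

Write the coordinates of $\C^N$ as $z_\iota=u_\iota+\ii v_\iota$, and let $n_\iota$ be their frequencies. The form
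\[
\alpha_1=\frac1{2\pi\|z\|^2}\sum_\iota\frac{u_\iota\,dv_\iota-v_\iota\,du_\iota}{n_\iota}
\]
on $\C^N\setminus0$ is invariant under the circle, and it agrees with $\alpha_0$ on the generator of the action. Both this generator and the radial vector field lie in the kernel of $d\alpha_1$. Hence $(d\alpha_1)^N=0$.

Choose a smooth function $\chi\colon\R\to[0,1]$ which is $0$ on $(-\infty,\delta/2]$ and $1$ on $[\delta,\infty)$. Then
\[
\alpha=\chi(\|z\|^2)\,\alpha_1+\big(1-\chi(\|z\|^2)\big)\,\alpha_0
\]
is a smooth connection on $E_n\times\C^N$. We write $\varpi=-d\alpha$, and we note that $\varpi^N=0$ wherever $\|z\|^2\geq\delta$.

We also modify the occupation measure. Let $\psi(\nu)\in\mathcal P$ be the normalization of the measure
\[
y\longmapsto\nu(y)\Big(\big(\nu(B(y,50\ell))-\tfrac12\big)_++\big(0.9-Q(\nu)\big)_+\Big),
\]
where $B(y,R)$ is the closed ball. The total mass is at least $(Q-\frac12)_++(0.9-Q)_+\geq0.4$. So $\psi$ is $G$-equivariant and Lipschitz for the $\ell^1$-metric, with an absolute constant. It does not enlarge supports.

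We always pull forms back along the Lipschitz map $\theta\mapsto(\theta,z,\psi)$. A basic form then gives a form on $\Delta^n$, defined almost everywhere, and Stokes' theorem applies. Let $D$ be the cardinality of a ball of radius $100\ell$.

\begin{lemma}\label{dichotomy}
At almost every point of $\Delta^n$, one of the following holds.
\begin{enumerate}
\item $\varpi^N=0$.
\item There is a subset of $G$ of diameter at most $100\ell$ outside of which $\psi_y=0$ and $d\psi_y=0$. In particular $d\psi$ has rank less than $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\|z\|^2\geq\delta$ we are in case i). Otherwise $Q(\nu)>0.9$ by Proposition \ref{concentration}. Then $\psi$ is supported on points $y$ with $\nu(B(y,50\ell))>1/2$, and any two of these balls meet. Finally, a non-negative function has zero differential at every interior zero at which it is differentiable.
\end{proof}

For an $m$-loop, we identify $\Delta^m$ with the slice $\theta_0=0$. It has coordinates $\theta_1,\dots,\theta_m$ and volume $L^m/m!$.

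\begin{prop}\label{curvature}
There is a constant $\kappa_0$, depending only on $\rho$ and in particular not on $C$, with the following property. Let $x$ be an $m$-loop of length at most $L$, and let $2i\leq m$. Then the absolute value of each coefficient of $\varpi^i$ in these coordinates has mean at most
\[
P(m)\,e^{\kappa_0L}\,i!\,L^{-2i}
\]
over the simplex.
\end{prop}

\begin{proof}
We first bound the derivatives of $z$. Moving $\theta_k$ changes $\log\mu_r(s)$ at a rate of at most $\beta d_k/w\leq d_k$, and only for $s\in[\theta_k-w,\theta_k]$. It changes $q_h$ at a rate whose mean absolute value is at most $2/L$. Hence
\begin{equation}\label{derivatives}
|\partial_kz_{r,n}|\leq2d_k\,\bar\mu_r([\theta_k-w,\theta_k]),\qquad|\partial_kz'_{h,n}|\leq2/L.
\end{equation}
We can write $d\alpha=\Omega+d\|z\|^2\wedge\eta$, where
\[
\Omega=(1-\chi)\,d\alpha_0+\frac{\chi}{\pi\|z\|^2}\sum_\iota\frac{du_\iota\wedge dv_\iota}{n_\iota}.
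\]
By \eqref{derivatives}, the coefficients of $d\|z\|^2$, of $\eta$ and of $\alpha$ are bounded by $P(m)$. The square of $d\|z\|^2\wedge\eta$ is zero. So it suffices to prove the estimate for the powers of $\Omega$.

\emph{Reduction to a determinant.} Divide $\R/L\Z$ into $2F$ equal intervals $J_b$. Their length lies between $w/10$ and $w/8$. Let $m_b$ be the number of $k\in\{1,\dots,m\}$ with $\theta_k\in J_b$. For $\theta_k\in J_b$ put $A_k=2(1+d_k)^2m_b$. Consider the positive definite quadratic form
\[
S=L^{-2}\sum_kA_k\,d\theta_k^2+\frac\chi{\pi\|z\|^2}\sum_\iota\frac{|dz_\iota|^2}{n_\iota}.
\]
Since $A_k\geq2$, the Cauchy--Schwarz inequality gives $|\Omega(U,V)|^2\leq S(U)S(V)$ for all tangent vectors $U,V$.

Let $I$ be a set of $2i$ coordinates. The corresponding coefficient of $\Omega^i$ is $i!$ times the Pfaffian of $\Omega|_I$. It is therefore at most $i!\det(S|_I)^{1/2}$ in absolute value. Each $|dz_\iota|^2$ has rank at most two, and $\det(1+U+V)\leq\det(1+U)\det(1+V)$ for positive semidefinite matrices. It follows that
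\begin{equation}\label{determinant}
\det(S|_I)^{1/2}\leq L^{-2i}\prod_{k=1}^mA_k^{1/2}\prod_\iota(1+\tau_\iota),
\end{equation}
where
\[
\tau_\iota=\frac{\chi L^2}{\pi n_\iota\|z\|^2}\sum_k\frac{|\partial_kz_\iota|^2}{A_k}.
\]

\emph{The factors $1+\tau_\iota$.} The Fej\'er kernel of order $F$ is non-negative, and it is $\gtrsim F$ on $[-L/2F,L/2F]$. Integrating it against $\bar\mu_r\times\bar\mu_r$ gives
\[
\sum_b\bar\mu_r(J_b)^2\lesssim\frac{1+\|z\|^2}{F}.
\]
If $\theta_k\in J_b$, then $[\theta_k-w,\theta_k]$ is covered by $J_b$ and the ten preceding intervals. So \eqref{derivatives} gives $\sum_k|\partial_kz_{r,n}|^2/A_k\lesssim(1+\|z\|^2)/F$. We have $\|z\|^2\geq\delta/2$ wherever $\chi\neq0$. Therefore
\[
\tau_{r,n}\lesssim\frac{L^2}{nF}\leq w^2\,\frac Fn,\qquad\tau'_{h,n}\lesssim\frac mn\leq h\,\frac{F_h}n,
\]
where the second bound is for the coordinates $z'_{h,n}$.

For $M\geq0$ and any integer $f\geq1$ we have $\prod_{n\leq f}(1+Mf/n)\leq(e(1+M))^f$. Now $TF\leq m$ and $F_h\lesssim L/h$, and $\log w\lesssim\rho C$. We conclude that
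\[
\log\prod_\iota(1+\tau_\iota)\lesssim m\log w+L\sum_h\frac{\log h}h\lesssim\rho L.
\]

\emph{The factors $A_k$.} We have $\prod_k(1+d_k)\leq e^L$. It remains to bound the mean of $\prod_bm_b^{m_b/2}$. On the simplex, the $\theta_k$ are the order statistics of $m$ independent uniform points. So $(m_b)$ takes a given value with probability $m!\,(2F)^{-m}/\prod_bm_b!$, and there are at most $2^{m+2F}$ values. Since $m_b^{m_b}\leq e^{m_b}m_b!$, the mean of $\prod_bm_b^{m_b}$ is at most
\[
e^m\,m!\,(2F)^{-m}\,2^{m+2F}\leq(2ew)^m\,2^{2F}\leq e^{O(\rho L)}.
\]
Inserting these bounds into \eqref{determinant} proves the proposition.
\end{proof}

\section{The pairing with \texorpdfstring{$K$}{K}-theory}\label{secpairing}

We keep the notation of \S\ref{secloc} and set $\kappa=\kappa_0+1$. The aim of this section is the following result.

\begin{theorem}\label{pairing}
Let $G$ be a finitely generated group, $c$ a cocycle of degree $2l$, and $X$ a compact convex $G$-space. Let $e_0,e_1\in\bar e+\cL[G]$ be idempotents such that $[e_0]-[\bar e]$ and $[e_1]-[\bar e]$ have the same image in $K_0(\ell^1_\kappa(G;C(X)\otimes\cK))$. Then $\langle c,e_0\rangle=\langle c,e_1\rangle$.
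\end{theorem}

\subsection{Cocycles with coefficients}

We norm the tangent vectors of $\mathcal P$ by the $\ell^1$-norm. Let $\mathfrak B$ be the algebra of families of kernels $a(p;x,y)\in B(H)$, for $p\in\mathcal P$ and $x,y\in G$, with the following properties:
\begin{enumerate}
\item $a(gp;gx,gy)=a(p;x,y)$ for all $g\in G$;
\item $a$ is smooth in $p$ on every simplex;
\item for every $n\geq0$, the $n$-th derivative in $p$ satisfies
\[
\|a\|_{(n)}=\sum_ge^{\kappa|g|}\sup_p\|a^{(n)}(p;1,g)\|<\infty.
\]
\end{enumerate}
The product is the composition of kernels for each fixed $p$. We put $\|a\|=\|a\|_{(0)}+\|a\|_{(1)}$. Using the trace norm instead defines an ideal $\mathfrak J\subset\mathfrak B$ and a norm $\|\cdot\|_{tr}$ on it.

If $a\in\mathfrak B$ has an inverse with finite norm $\|\cdot\|_{(0)}$, then this inverse lies in $\mathfrak B$. This follows by repeated use of $d(a^{-1})=-a^{-1}(da)a^{-1}$.

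We consider multilinear functionals $\Phi$ on $\mathfrak B$ which are defined whenever one argument lies in $\mathfrak J$. For $f\in\bar e+\mathfrak J$, let $\Phi[f]$ denote $\Phi(f,\dots,f)-\Phi(\bar e,\dots,\bar e)$. This is interpreted by expanding $f=\bar e+(f-\bar e)$ and omitting the term without $f-\bar e$. We write $b$ for the Hochschild coboundary.

\begin{prop}\label{cocycle}
Let $C\geq1$, and let $m=2l+2j$ be sufficiently large. There is a continuous cyclic functional $\Phi$ of $m+1$ variables with the following properties.
\begin{enumerate}
\item If $e\in\bar e+\cL[G]$ is an idempotent supported in the ball of radius $C/2$, regarded as a constant family, then $\Phi[e]=\langle c_j,e\rangle$.
\item For $a_0\in\mathfrak J$ and $a_1,\dots,a_{m+1}\in\mathfrak B$,
\[
|b\Phi(a_0,\dots,a_{m+1})|\leq P(m)\,e^{-Cm}\,\frac{j!}{m!}\,\|a_0\|_{tr}\prod_{k=1}^{m+1}\|a_k\|.
\]
\end{enumerate}
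\end{prop}

\begin{proof}
By \eqref{rank} we may assume $j-D\geq N$. The forms $\vartheta_k=d\theta_k/L-\alpha$ on $E_n\times\C^N$ are basic, and $d\vartheta_k=\varpi$.

\emph{The forms.} Let $f_0,\dots,f_n$ be smooth operator-valued functions on $\mathcal P$, one of them of trace class. For $I\subset\{0,\dots,n\}$, put $f_k^I=df_k\wedge\vartheta_k$ if $k\in I$, and $f_k^I=f_k$ otherwise. Define the basic $m$-form
\[
\Psi(f_0,\dots,f_n)=\sum_{|I|\leq D}\varpi^{j-|I|}\wedge\Tr(f_0^I\cdots f_n^I)\wedge W_c.
\]
All the factors have even degree, so $\Psi$ is compatible with cyclic relabelling. On the face $t_k=0$ we have $\vartheta_k=\vartheta_{k+1}$. By the Leibniz rule, $\Psi$ restricts there to the form in which $f_k$ and $f_{k+1}$ are replaced by their product.

We have $d(df_k\wedge\vartheta_k)=-df_k\wedge\varpi$. So in $d\Psi$, the term for $I$ in which $f_k$ is differentiated, for $k\notin I$, cancels against a term for $I\cup\{k\}$, unless $|I|=D$. Each remaining term contains $\varpi^{j-D}$ and $D+1$ differentials of functions on $\mathcal P$. By Lemma \ref{dichotomy}, the pullback of $d\Psi$ along $(z,\psi)$ vanishes for every loop of length at most $L$.

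\emph{Their size.} Let $x$ be an $m$-loop of length at most $L$. Where $\varpi^{j-|I|}\neq0$, case ii) of Lemma \ref{dichotomy} holds. There $\psi^*W_c$ involves only the values of $c$ on tuples of diameter at most $100\ell$. Up to translation there are finitely many such tuples, independently of $m$.

The factors of $\Psi$ other than $\varpi^{j-|I|}$ thus form a differential form of degree at most $2l+2D$. Its coefficients are at most $P(m)\prod_k|f_k|$. Here $|f_k|$ is the $C^1$-norm, taken in trace norm for one value of $k$. There are at most $P(m)$ sets $I$. By Proposition \ref{curvature},
\begin{equation}\label{size}
\Big|\int_{\Delta^m}\Psi(f_0,\dots,f_m)\Big|\leq P(m)\,e^{\kappa_0L}\,\frac{j!}{m!}\prod_k|f_k|.
\end{equation}

\emph{The functional.} We take the expectation over the weights $Y$ and define
\[
\Phi(a_0,\dots,a_m)=\sum_{x_m=1,\ |x|\leq L}\E\int_{\Delta^m}\Psi\big(a_0(\,\cdot\,;x_m,x_0),\dots,a_m(\,\cdot\,;x_{m-1},x_m)\big).
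\]
The sum is finite. Since the law of $Y$ is invariant, each summand is unchanged if $x$ is translated. So we may regard the sum as running over $G$-orbits of loops, and it follows that $\Phi$ is cyclic.

Expand the products in $b\Phi(a_0,\dots,a_{m+1})$. We obtain an absolutely convergent sum over the orbits of $(m+1)$-loops $x$. The term for $x$ is the alternating sum of the integrals over those faces of $x$ which have length at most $L$. If $|x|\leq L$ all faces occur, and the term vanishes by Stokes' theorem. For $|x|>L$ we apply \eqref{size} to each face. The sum over these $x$ of the products of the $C^1$-norms is at most $e^{-\kappa L}\|a_0\|_{tr}\prod_{k\geq1}\|a_k\|$. As $\kappa=\kappa_0+1$ and $L=Cm$, this proves ii).

For constant families only $I=\emptyset$ contributes. So $\Phi[e]=\langle\Theta,e\rangle$ for the cyclic cochain
\[
\Theta(x)=\E\int_{\Delta^m}\varpi^j\wedge\psi^*W_c
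\]
of range $L$. For $\tau\in[0,1]$, interpolate linearly between $\alpha_0$ and $\alpha$, and between $\nu$ and $\psi$. The form $(-d\alpha_\tau)^j\wedge\psi_\tau^*W_c$ on $\Delta^n\times[0,1]$ is closed, and compatible with faces and relabelling. For each loop, its integral over $\Delta^{m-1}\times[0,1]$ is bounded independently of $Y$, by \eqref{derivatives}. The expectation of this integral is a cyclic cochain of range $L$ with coboundary $\pm(\Theta-c_j)$. This proves i).
\end{proof}

\subsection{Invariance of the pairing}

\begin{proof}[Proof of \ref{pairing}]
Let $\mathcal A=\ell^1_\kappa(G;C(X)\otimes\cK)$. We may stabilize $e_0$, $e_1$ and $\bar e$ by scalar projections, since this does not change the pairings. Then there is an invertible matrix $u$ over the unitization of $\mathcal A$ with $ue_0u^{-1}=e_1$. Its scalar part commutes with $\bar e$. Conjugating $e_1$ by a scalar matrix which commutes with $\bar e$ does not change $\langle c,e_1\rangle$. So we may assume that $u\in1+\mathcal A$.

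Choose $o\in X$, and let $\sigma\colon\mathcal P\to X$ be the affine equivariant map $\sigma(p)=\sum_yp_y\,yo$. The formula
\[
a(p;x,y)=a_{x^{-1}y}\big(x^{-1}\sigma(p)\big)
\]
defines a homomorphism from $\mathcal A$ to families of kernels. It is contractive for $\|\cdot\|_{(0)}$.

Let $\mathcal A_0\subset\mathcal A$ consist of the finitely supported elements whose coefficients are polynomials in continuous affine functions on $X$, with values in finite rank operators. By the Stone--Weierstrass theorem $\mathcal A_0$ is dense. An affine function bounded by $1$ pulls back to a function on $\mathcal P$ with derivative bounded by $1$. Hence $\mathcal A_0$ maps into $\mathfrak J$.

Choose $u'\in1+\mathcal A_0$ close to $u$, and put
\[
v=e_1u'e_0+(1-e_1)u'(1-e_0).
\]
Then $e_1v=ve_0$. For $u'=u$ this formula gives $u$, so $v$ is invertible if $u'$ is close enough. Its image lies in $1+\mathfrak J$, and hence so does the image of $v^{-1}$.

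Let $R_s$ be the $2\times2$ rotation matrix with angle $s\in[0,\pi/2]$. We define
\[
U_s=(v\oplus1)\,R_s\,(v^{-1}\oplus1)\,R_s^{-1}\in1+\mathfrak J,\qquad f_s=U_s(e_0\oplus0)U_s^{-1}.
\]
This is a smooth path of idempotents from $e_0\oplus0$ to $e_1\oplus0$. It satisfies $\dot f_s=[V_s,f_s]$, where $V_s=\dot U_sU_s^{-1}\in\mathfrak J$.

Let $M\geq1$ be an upper bound for all $\|f_s\|$. We now choose $C$ so large that $Me^{-C}\leq1/2$ and that $e_0,e_1$ are supported in the ball of radius $C/2$. This is legitimate because $\kappa$, and therefore $M$, does not depend on $C$. Let $\Phi$ be as in Proposition \ref{cocycle}. Since $m$ is even and $\Phi$ is cyclic,
\[
\frac d{ds}\Phi[f_s]=(m+1)\,\Phi(\dot f_s,f_s,\dots,f_s)=(m+1)\,b\Phi(V_s,f_s,\dots,f_s).
\]
Integrating over $s$ and using both parts of Proposition \ref{cocycle}, we obtain
\[
|\langle c_j,e_1\rangle-\langle c_j,e_0\rangle|\leq P(m)\,2^{-m}\,\frac{j!}{m!}.
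\]
We have $j\leq m/2$. So Lemma \ref{periodicity} gives $|\langle c,e_1\rangle-\langle c,e_0\rangle|\leq P(m)2^{-m}$. Now let $m$ tend to infinity.
\end{proof}

\section{Assembly maps}\label{secassembly}

\subsection{The reality of the Chern character}

\begin{prop}\label{reality}
Let $G$ be finitely generated and coarsely embeddable, and let $y\in KH_{2n}(\cL[G])$. Then for every $k$, the component of $\ch_G(y)$ in $H_{2n-2k}(G;\C)$ lies in $H_{2n-2k}(G;\R(k))$.
\end{prop}

\begin{proof}
By \S\ref{secreg} i), we may assume that $n=0$ and $y=[e]-[\bar e]$. In a $C^*$-algebra every idempotent is equivalent to its adjoint. So by Theorem \ref{banach}, the classes $[e]-[\bar e]$ and $[e^*]-[\bar e]$ agree in $K_0(\ell^1_\kappa(G;C(X)\otimes\cK))$ for a suitable $X$.

Let $c$ be a real cocycle of degree $2l$. Theorem \ref{pairing} and \eqref{adjoint} give
\[
\langle c,e\rangle=\langle c,e^*\rangle=(-1)^l\,\overline{\langle c,e\rangle}.
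\]
Thus $\langle c,e\rangle\in\R(-l)$. Real cocycles separate real homology classes, so the claim follows from \S\ref{secreg} ii).
\end{proof}

\subsection{Algebraic \texorpdfstring{$K$}{K}-theory}

\begin{theorem}\label{main}
Let $G$ be coarsely embeddable and $\cO$ the ring of integers of a number field. Then $BG_+\wedge K(\cO)\to K(\cO[G])$ is injective on rational homotopy groups.
\end{theorem}

\begin{proof}
Both sides commute with directed unions of groups, so we may assume that $G$ is finitely generated. Let
\[
\zeta=\sum_q\zeta_q,\qquad\zeta_q\in H_{n-q}(G;\Q)\otimes K_q(\cO),
\]
be an element of the kernel. The assembly map of $G\times\Z$ factors through $S^1_+\wedge K(\cO[G])$. So $\zeta\times[S^1]$ lies in its kernel, and this class is non-zero if $\zeta$ is. Since $G\times\Z$ is coarsely embeddable, we may assume that $n$ is odd.

Follow assembly by the Dennis trace to $HH_n(\C[G])$ and the projection onto $H_n(G;\C)$. This composite is injective on the summand $q=0$ and zero on the others. Hence $\zeta_0=0$. By \S\ref{secreg} iv), only the summands with $q=2k-1$ remain.

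Fix an embedding $\cO\to\C$, and map $K_{2k-1}(\cO)$ to $K_{2k-1}(\cL)$. Since $KH_{2k-1}(\cL)=0$, the image of each $\zeta_{2k-1}$ lifts to an element
\[
\tilde\zeta_{2k-1}\in H_{n+1-2k}(G;\Q)\otimes K^{nil}_{2k-1}(\cL).
\]
The assembly of $\sum_k\tilde\zeta_{2k-1}$ maps to zero in $K_n(\cL[G])\otimes\Q$. It is therefore equal to $\partial y$ for some $y\in KH_{n+1}(\cL[G])\otimes\Q$.

Apply $\reg_G$. We find that $(\mathrm{id}\otimes\reg_1)(\tilde\zeta_{2k-1})$ is, up to sign, the component of $\ch_G(y)$ in $H_{n+1-2k}(G;\C)$. By Proposition \ref{reality} this component lies in $H_{n+1-2k}(G;\R(k))$. In other words,
\[
(\mathrm{id}\otimes r_k)(\zeta_{2k-1})=0\quad\text{in}\quad H_{n+1-2k}(G;\Q)\otimes\C/\R(k).
\]
This holds for every embedding of $\cO$. By \S\ref{secreg} iv), $\zeta_{2k-1}=0$ for all $k$.
\end{proof}

\subsection{Real algebraic \texorpdfstring{$K$}{K}-theory}

\begin{cor}
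If $G$ is coarsely embeddable, then $BG_+\wedge\GW(\Z)\to\GW(\Z[G])$ is injective on rational homotopy groups.
\end{cor}

\begin{proof}
There is a natural fibre sequence $K_{h\Z/2}\to\GW\to L$, which splits naturally after inverting $2$ \cite{CDH}. So the rational assembly map for $\GW$ is the sum of two maps. The first is induced on $\Z/2$-coinvariants by the rational assembly map for $K$-theory, and it is injective by Theorem \ref{main}. The second is the rational assembly map for $L$-theory. Its injectivity is the classical Novikov conjecture, which holds for $G$ by \cite[Theorem 6.1]{STY}.
\end{proof}

\appendix
\section{Random weights}\label{appweights}

In this appendix we prove Proposition \ref{weights}. Let $c_1$ and $c_2$ be large absolute constants, and put
\[
\varepsilon=e^{-c_2\rho C},\qquad\beta=20\rho/\varepsilon,\qquad w=\lceil c_1\beta^2\rceil,\qquad T=\lfloor w/40C\rfloor.
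\]
These satisfy the numerical conditions of the proposition, and $T\geq w/80C$.

\subsection{Rounding of arcs}

A \emph{grid arc} is an arc of the following kind. Each of the $2w$ unit intervals of $[0,2w]$ is divided into equal parts, there are at most $2w+\ell$ parts in total, and the arc is constant on each part. A grid arc is determined by its initial value, the numbers of parts, the lengths of its jumps and the jumps themselves. So there are at most
\[
2^{2w+\ell}\cdot2^{2w+2\ell}\cdot e^{\rho\ell}=e^{O(\rho w)}
\]
grid arcs with a given initial value.

\begin{lemma}\label{rounding}
For every arc $\gamma$ there is a random grid arc $\tilde\gamma$, with values in the image of $\gamma$, such that for all bounded positive weights and all $r$,
\[
\E\,|\Lambda_r(\tilde\gamma)-\Lambda_r(\gamma)|\leq\Lambda_r(\gamma)/100.
\]
\end{lemma}

\begin{proof}
If $\gamma$ has variation $n$ in the interior of a unit interval, divide that interval into $\max(1,n)$ equal parts. On each part $J$, let $\tilde\gamma$ be the value of $\gamma$ at a uniform random point of $J$. Make these choices independently. The variation of $\tilde\gamma$ is at most that of $\gamma$.

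For fixed $v$ and $s$, consider
\[
\Delta=\frac1w\int_s^{s+w}\big(d(v,\tilde\gamma(u))-d(v,\gamma(u))\big)\,du.
\]
This is a sum of $O(w)$ independent terms, one for each part, and each term is bounded by $1/w$. All the terms have mean zero, except for the two parts which contain an endpoint of $[s,s+w]$. By the inequalities of Jensen and Hoeffding, both $\E e^{-\beta\Delta}$ and $\E e^{-2\beta\Delta}$ are equal to $1+O(\beta^2/w)$. For large $c_1$ this gives $\E(e^{-\beta\Delta}-1)^2\leq10^{-4}$, and so $\E|e^{-\beta\Delta}-1|\leq1/100$. Now sum over $v$ with the weights and integrate over $s$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of \ref{weights}]
Let $Y^0_{r,v}$ be independent positive stable variables with $\E e^{-uY^0}=e^{-u^\varepsilon}$. Put $\Gamma=e^{\beta\ell}$, and let $Y_{r,v}$ be the point of $[\Gamma^{-1},\Gamma]$ nearest to $Y^0_{r,v}$.

\emph{Truncation.} For an arc $\gamma$, let $\Lambda^{loc}_r(\gamma)$ be the part of $\Lambda_r(\gamma)$ which comes from the $v$ with $d(v,\gamma(0))\leq10\ell$. The term $v=\gamma(0)$ contributes at least $we^{-2\beta\ell}$. The omitted terms contribute at most
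\[
we^{2\beta\ell}\sum_{n>10\ell}e^{-(\beta-\rho)n}\leq we^{-2\beta\ell}.
\]
So for all weights in $[\Gamma^{-1},\Gamma]$ we have
\begin{equation}\label{local}
\Lambda^{loc}_r\leq\Lambda_r\leq2\Lambda_r^{loc}.
\end{equation}

\emph{Bad events.} Let $\gamma,\gamma'$ be grid arcs with $28\ell\leq d(\gamma(0),\gamma'(0))\leq102\ell$. The \emph{bad event} of this pair is that
\begin{equation}\label{bad}
10^{-2}\leq\Lambda^{loc}_r(\gamma)/\Lambda^{loc}_r(\gamma')\leq10^2
\end{equation}
holds for at least $T/2$ values of $r$. We estimate its probability. The numerator and the denominator depend on the weights in two disjoint balls.

The Laplace transform shows that $Y^0\notin[\Gamma^{-1},\Gamma]$ with probability at most $5\Gamma^{-\varepsilon}=5e^{-20\rho\ell}$. So for fixed $r$, we have $Y=Y^0$ on both balls outside an event of probability at most $10e^{-10\rho\ell}\leq\varepsilon$.

A positive linear combination $S$ of the variables $Y^0_{r,v}$ has Laplace transform $e^{-\lambda u^\varepsilon}$ for some $\lambda>0$. For $M>0$, put $\tau=\lambda M^{-\varepsilon}$. Then
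\[
\E\big(e^{-S/M}-e^{-2S/M}\big)=e^{-\tau}-e^{-2^\varepsilon\tau}\leq(2^\varepsilon-1)\,\tau e^{-\tau}\leq\varepsilon.
\]
The integrand is non-negative, and it is at least $10^{-4}/2$ when $10^{-4}M\leq S\leq M$. This range of $S$ therefore has probability at most $2\cdot10^4\varepsilon$.

Conditioning on the denominator, we see that \eqref{bad} has probability at most $10^5\varepsilon$. The different values of $r$ are independent. So the bad event has probability at most
\[
2^T(10^5\varepsilon)^{T/2}\leq\exp\Big(-\frac{(c_2\rho C-13)\,w}{160C}\Big).
\]
Each bad event shares variables with at most $e^{O(\rho w)}$ others. For large $c_2$, the condition of the Lov\'asz local lemma is satisfied: $e$ times this probability, times one more than this number of events, is at most $1$.

\emph{Resampling.} We run the algorithm of Moser and Tardos \cite{MT} in a way which respects the action of $G$. In each round, give every bad event a new independent uniform priority. Then resample the variables of each bad event which currently holds and whose priority exceeds that of all the events with which it shares a variable. These events involve disjoint sets of variables.

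The witness tree estimate of \cite{MT} depends neither on the number of events nor on the order of resampling. It shows that each event is resampled only finitely often, almost surely. So every variable eventually becomes constant. No bad event holds in the limit, since otherwise it would be resampled with a fixed positive probability in every later round. The procedure commutes with translations, so the law of the limit is $G$-invariant.

\emph{Conclusion.} Let $Y$ be a family of weights for which no bad event holds. Suppose that $\gamma$ and $\gamma'$ are arcs with $30\ell\leq d(\gamma(0),\gamma'(0))\leq100\ell$, and that $\Lambda_r(\gamma)/\Lambda_r(\gamma')\in[\frac13,3]$ for all $r$. Round both arcs as in Lemma \ref{rounding}. By Markov's inequality, the expected number of $r$ for which one of the two values of $\Lambda_r$ changes by more than a factor $2$ is at most $T/25$.

So there are grid arcs $\tilde\gamma$ and $\tilde\gamma'$ such that $\Lambda_r(\tilde\gamma)/\Lambda_r(\tilde\gamma')\in[\frac1{12},12]$ for at least $T/2$ values of $r$. The distance between their initial values lies in $[28\ell,102\ell]$. By \eqref{local} their bad event holds, which is a contradiction.
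\end{proof}

\end{document}
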